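\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{ntn}{Notation}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\en}[1]{\mu_{\langle #1\rangle}}

\title{On singularity of energy measures and rigidity of couplings:\\ Diffusions that can only be coupled independently}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
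We call a diffusion \emph{rigid} if, in every co-adapted coupling, its two copies agree up to a stopping time and are conditionally independent and never equal afterwards. From distinct starting points, the independent coupling is then the only co-adapted one. We prove that Liouville Brownian motion is almost surely rigid for every $\gamma\in(0,2)$. We also construct rigid diffusions satisfying full off-diagonal heat kernel estimates with any prescribed doubling scale function $\Psi$ at small scales for which $\Psi(r)/r^{2}$ decreases to $0$ as $r\downarrow0$, however slowly. This condition is sharp: Gaussian estimates exclude rigidity. Our rigid diffusions are not the one-point motions of any non-trivial stochastic flow. The mechanism is the singularity of the energy measures, which in these examples makes the quadratic variations of two separated copies mutually singular, however the copies are steered.
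\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the probabilistic consequences of the singularity of energy measures. Let $(K,d,m,\mathcal E,\mathcal F)$ be a \emph{metric measure Dirichlet space}, that is, a strongly local regular symmetric Dirichlet space over a complete metric space with more than one point. The \emph{energy measure} of a bounded $u\in\mathcal F$ is determined by
\[
\int_K f\,d\en u=\mathcal E(u,fu)-\tfrac12\mathcal E(u^{2},f),\qquad f\in\mathcal F\cap C_{\mathrm c}(K),
\]
and that of a general $u\in\mathcal F$ is obtained by truncation \cite[Section 3.2]{FOT}. It describes where the martingale part of $u(X_t)$ accumulates its quadratic variation, $X$ being the associated diffusion.

On fractals, energy measures tend to be singular with respect to $m$. This was discovered by Kusuoka \cite{Kus} and extended to many self-similar sets in \cite{BST,Hin}; see \cite{AE} for a recent geometric application. Kajino and Murugan \cite{KM20} derived the singularity from heat kernel estimates alone. To state their result, let $\Psi$ be a homeomorphism of $[0,\infty)$ such that, for some $C\geq1$ and $1<\beta_0\leq\beta_1$,
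\begin{equation}\label{eq:Psi}
C^{-1}(R/r)^{\beta_0}\leq\Psi(R)/\Psi(r)\leq C(R/r)^{\beta_1},\qquad 0<r\leq R,
\end{equation}
and put $\Phi(s):=\sup_{r>0}(s/r-1/\Psi(r))$. The \emph{full off-diagonal heat kernel estimates} $\mathrm{fHKE}(\Psi)$ require a heat kernel with
\[
\frac{c_1\exp\bigl(-c_2t\Phi(d(x,y)/t)\bigr)}{m(B_d(x,\Psi^{-1}(t)))}\leq p_t(x,y)\leq
\frac{c_3\exp\bigl(-c_4t\Phi(d(x,y)/t)\bigr)}{m(B_d(x,\Psi^{-1}(t)))}
\]
for all $t>0$ and $m$-a.e.\ $x,y$.

\begin{thm}[{\cite[Theorem 2.13]{KM20}, in the form of \cite[Theorem 1.1]{Kaj}}]\label{thm:KM}
Assume $\mathrm{fHKE}(\Psi)$.
\begin{enumerate}
\item If $\liminf_{\lambda\to\infty}\liminf_{r\downarrow0}\lambda^{2}\Psi(r/\lambda)/\Psi(r)=0$, then $\en u\perp m$ for all $u\in\mathcal F$.
\item If $\limsup_{r\downarrow0}\Psi(r)/r^{2}>0$, then a Borel set is $m$-null exactly when it is $\en u$-null for all $u\in\mathcal F$.
\end{enumerate}
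\end{thm}

It was conjectured in \cite[Conjecture 2.15]{KM20} that $\Psi(r)/r^{2}\to0$ suffices for singularity. Kajino \cite{Kaj} constructed thin Sierpi\'nski gaskets with singular energy measures for which this convergence is arbitrarily slow.

We ask what singularity means for the process. It turns out to obstruct one of the basic probabilistic tools of the subject, the co-adapted couplings, by which for instance Barlow and Bass \cite{BB} proved the Harnack inequality on Sierpi\'nski carpets.

\begin{dfn}\label{dfn:rigid}
Let $(P_x)_{x\in K}$ be the laws of a conservative diffusion. A \emph{co-adapted coupling} started at $(x,y)$ is a pair of continuous processes $X,Y$ with $X_0=x$ and $Y_0=y$, adapted to a filtration $(\sF_t)$ satisfying the usual conditions, such that for each $t\geq0$ the conditional laws of $X_{t+\cdot}$ and $Y_{t+\cdot}$ given $\sF_t$ are $P_{X_t}$ and $P_{Y_t}$.

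The diffusion is \emph{rigid} if every co-adapted coupling has the following property, where $T:=\inf\{t\mid X_t\neq Y_t\}$. On $\{T<\infty\}$ we have $X_t\neq Y_t$ for all $t>T$ a.s., and $X_{T+\cdot}$ and $Y_{T+\cdot}$ are conditionally independent given $\sF_T$.
\end{dfn}

Co-adapted couplings are also called immersed couplings \cite{Ken}, and they include all Markovian couplings. For $x\neq y$, rigidity says that $X$ and $Y$ are independent and never meet. A diffusion given by a non-degenerate stochastic differential equation with smooth coefficients is far from rigid, since the driving noises of two copies can be correlated at will. Our first main result is that the canonical diffusion of Liouville quantum gravity, constructed in \cite{GRV,Ber}, is rigid.

\begin{thm}\label{thm:LBM}
Let $\gamma\in(0,2)$. For almost every realization of the whole-plane Gaussian free field, the associated $\gamma$-Liouville Brownian motion is rigid.
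\end{thm}

The exceptional set of fields does not depend on the starting points, and the coupling may depend on the field in any way. Our second main result shows that rigidity becomes possible exactly when the heat kernel estimates cease to be Gaussian.

\begin{thm}\label{thm:threshold}
\begin{enumerate}
\item Let $\eta\colon[0,1]\to[0,1]$ be continuous, non-decreasing and positive on $(0,1]$, with $\eta(0)=0$, $\eta(1)=1$ and $\sup_{r\in(0,1]}\eta(r)/\eta(r/2)<\infty$. Put $\Psi(r):=r^{2}\eta(r\wedge1)$. Then there is a metric measure Dirichlet space, with a geodesic metric on $K=\R^{2}$, which satisfies $\mathrm{fHKE}(\Psi)$, has singular energy measures, and whose diffusion is rigid.
\item If a metric measure Dirichlet space satisfies $\mathrm{fHKE}(\Psi)$ with $\limsup_{r\downarrow0}\Psi(r)/r^{2}>0$, then from every pair of starting points there is a co-adapted coupling in which $X$ and $Y$ are not independent.
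\end{enumerate}
\end{thm}

Part (1) covers every walk dimension $\beta>2$ at small scales, as well as all the scale functions in \cite[Theorem 5.1]{Kaj}. The rigid diffusions of both theorems carry no non-trivial stochastic flow, and the filtration of each contains no co-adapted copy of the process other than the process itself (Corollary \ref{cor:flow}).

\begin{rmk}
\begin{enumerate}
\item Theorem \ref{thm:threshold} does not decide the conjecture in \cite{KM20}, which is a statement about all spaces with a given $\Psi$. Also, singularity alone does not imply rigidity: the Sierpi\'nski gasket has reflection couplings and a coalescing flow \cite{BGS}. What singularity is equivalent to is that the diffusion cannot be correlated with a Brownian motion (Proposition \ref{prop:BM}).
\item The study of a process through its jointly immersed copies goes back to Tsirelson \cite{Tsi}. \'Emery and Schachermayer \cite{ES} showed in this spirit that a time change can turn a Brownian filtration into a non-Brownian one. Those works exclude particular families of couplings, whereas rigidity describes all couplings; it is an analogue of Rudolph's minimal self-joinings \cite{Rud}. Barlow \cite{Bar} studied the relation between coupling and the elliptic Harnack inequality on graphs.
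\end{enumerate}
\end{rmk}

Our examples are time changes of planar Brownian motion. Two copies can be correlated only while their Brownian clocks run at comparable rates. Differentiating one clock with respect to the other, we find that correlation produces two distinct Lebesgue-typical points around which $m$ has asymptotically the same profile. The coupling is free to choose an exceptional pair, so we must exclude \emph{all} pairs of typical points at once. For the Liouville measure we do this by a count: locating a pair has a fixed exponential cost per scale, while matching the two profiles ever more accurately has an unbounded one.

Section \ref{sec:BM} relates singularity to couplings with Brownian motion and proves Theorem \ref{thm:threshold}-(2). Section \ref{sec:criterion} gives the criterion for rigidity. We verify it for the Liouville measure in Section \ref{sec:LBM}, and for the examples of Theorem \ref{thm:threshold}-(1) in Section \ref{sec:examples}.

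\begin{ntn}
\begin{enumerate}
\item $B_d(x,r)$ is the open ball for a metric $d$, and $B(x,r)$ is the open Euclidean ball.
\item $f\asymp g$ means that $f/g$ is bounded above and below by positive constants.
\item $R_\lambda$ is the resolvent of the diffusion under discussion. All our diffusions are right processes, so $t\mapsto R_\lambda f(X_t)$ is a.s.\ right-continuous for bounded continuous $f$. By the usual discretization, the Markov property in Definition \ref{dfn:rigid} therefore extends to stopping times and survives the usual augmentation of a filtration. It also implies that martingales of the natural filtration of $X$, or of $Y$, are $(\sF_t)$-martingales.
\item The standard results of stochastic calculus that we use are in \cite{RY}.
\end{enumerate}
\end{ntn}

\section{Singularity and couplings with Brownian motion}\label{sec:BM}

In this section $(K,d,m,\mathcal E,\mathcal F)$ satisfies $\mathrm{fHKE}(\Psi)$. It then has a continuous heat kernel, which is the transition density of a conservative Feller diffusion $X$ from every starting point; see \cite{BGK,Lie}. Let $\mathcal D$ be the set of functions $u=R_\lambda f$ with $\lambda>0$ and $f\in C_{\mathrm c}(K)$. For such $u$,
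\[
M^u_t:=u(X_t)-u(X_0)-\int_0^t(\lambda u-f)(X_s)\,ds
\]
is a continuous martingale under every $P_x$, bounded on bounded time intervals. These martingale properties characterize $P_x$ among laws started at $x$, because they determine the conditional Laplace transforms of $s\mapsto f(X_{t+s})$.

The set $\mathcal D$ is dense in $\mathcal F$, and for Borel sets $E$ and $u,v\in\mathcal F$ we have
\begin{equation}\label{eq:cont}
\bigl|\en u(E)^{1/2}-\en v(E)^{1/2}\bigr|\leq\mathcal E(u-v,u-v)^{1/2}.
\end{equation}
For $u\in\mathcal D$ choose an $m$-null Borel set $S_u$ and a Borel function $q_u\geq0$, vanishing on $S_u$, with $2\cdot\one_{K\setminus S_u}\en u=q_u\,m$.

\begin{lem}\label{lem:bracket}
For $u\in\mathcal D$ and $x\in K$, $P_x$-a.s.,
\[
\one_{K\setminus S_u}(X_t)\,d\langle M^u\rangle_t=q_u(X_t)\,dt
\qquad\text{and}\qquad\int_0^\infty\one_{S_u}(X_t)\,dt=0.
\]
\end{lem}

\begin{proof}
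The Revuz measure of $\langle M^u\rangle$ is $2\en u$ \cite[Theorem 5.2.3]{FOT}. By uniqueness in the Revuz correspondence, both identities hold for quasi-every $x$. For general $x$, apply the Markov property at time $\varepsilon$, use that $X_\varepsilon$ has a density, and let $\varepsilon\downarrow0$.
\end{proof}

\begin{prop}\label{prop:BM}
Fix $x\in K$. The following are equivalent.
\begin{enumerate}
\item $\en u\perp m$ for all $u\in\mathcal F$.
\item Whenever $X$ starts at $x$ and has the Markov property of Definition \ref{dfn:rigid} in a filtration $(\sF_t)$, it is independent of every real $(\sF_t)$-Brownian motion started at $0$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume (1), and let $W$ be such a Brownian motion. By Lemma \ref{lem:bracket}, $d\langle M^u\rangle_t\perp dt$, so $\langle M^u,W\rangle=0$ by the Kunita--Watanabe inequality. Let $\vartheta$ be a compactly supported deterministic step function and $D_\vartheta:=\exp(\int\vartheta\,dW-\frac12\int\vartheta^{2}dt)$. By Girsanov's theorem every $M^u$ is still a martingale under $D_\vartheta\PP$, so $X$ has law $P_x$ under this measure. The variables $D_\vartheta$ span a dense subspace of $L^{2}(\sigma(W))$, and (2) follows.

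If (1) fails, then by \eqref{eq:cont} there is $u\in\mathcal D$ such that $E:=\{q_u>0\}$ has positive measure. Let $W'$ be a Brownian motion independent of $X$, and put
\[
W_t:=\int_0^t(\one_Eq_u^{-1/2})(X_s)\,dM^u_s+\int_0^t\one_{K\setminus E}(X_s)\,dW'_s .
\]
By Lemma \ref{lem:bracket} and L\'evy's characterization, $W$ is a Brownian motion in the filtration of $(X,W')$. Since $\EE[W_1M_1^u]=\EE\int_0^1q_u(X_s)^{1/2}ds>0$, (2) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}-(2)]
Take a sequence $(u_k)$ in $\mathcal D$ that is dense in $\mathcal F$. By Theorem \ref{thm:KM}-(2) and \eqref{eq:cont}, the sets $\{q_{u_k}>0\}$ cover $K$ up to an $m$-null set. Choose disjoint Borel sets $E_k\subset\{q_{u_k}>0\}$ with the same union. Under every $P_x$,
\[
W_t:=\sum_k\int_0^t(\one_{E_k}q_{u_k}^{-1/2})(X_s)\,dM_s^{u_k}
\]
is a Brownian motion in the filtration of $X$.

We glue two copies along $W$, as Yamada and Watanabe do in \cite{YW}. Let $\pi_x(w,\cdot)$ be the conditional law of $X$ given $W=w$ under $P_x$. Sample a Brownian motion $W$, and then $(X,Y)$ from $\pi_x(W,\cdot)\otimes\pi_y(W,\cdot)$.

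Let $H,H'$ be sets of paths determined by time $t$. Under $P_y$ the increments of $W$ after $t$ are independent of the past. Hence $\pi_y(W,H')$ is a.s.\ a function of $W|_{[0,t]}$, and so of $X|_{[0,t]}$. For bounded measurable $\varphi$ this gives
\[
\EE[\varphi(X_{t+\cdot})\one_H(X)\one_{H'}(Y)]
=\EE[\varphi(X_{t+\cdot})\one_H(X)\pi_y(W,H')]
=\EE[P_{X_t}(\varphi)\one_H(X)\one_{H'}(Y)].
\]
The same holds with $X$ and $Y$ exchanged, so the coupling is co-adapted. It is not independent, because $W$ is a function of $X$ and also a function of $Y$.
\end{proof}

\section{A criterion for rigidity}\label{sec:criterion}

We now turn to time changes of the planar Brownian motion $\mathsf B$, whose expectation from $x$ is written $E_x$. Let $m$ be a non-zero Radon measure on $\R^{2}$ such that, for some $C,a>0$ and $\theta\in(0,1]$,
\begin{equation}\label{eq:frostman}
m(B(x,r))\leq C(1+|x|)^{a}r^{\theta},\qquad x\in\R^{2},\ r\in(0,1].
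\end{equation}
Then $m$ is smooth in the strict sense. It is therefore the Revuz measure of a positive continuous additive functional $F$ of $\mathsf B$, defined from every starting point \cite[Theorem 5.1.7]{FOT}, and $F_\infty=\infty$ by recurrence.

\begin{dfn}
Such a measure $m$ is \emph{admissible} if $F$ is a.s.\ strictly increasing from every starting point. The \emph{$m$-Brownian motion} is then $X_t:=\mathsf B_{A_t}$, where the \emph{clock} $A$ is the inverse function of $F$.
\end{dfn}

This is a conservative $m$-symmetric diffusion. Its Dirichlet form on $L^{2}(\R^{2},m)$ is regular and strongly local, with energy measures $\frac12|\nabla u|^{2}dx$ \cite[Section 6.2]{FOT}. Thus its energy measures are singular exactly when $m$ is singular with respect to Lebesgue measure. The coordinates of $X$ are continuous local martingales with $\langle X^i,X^j\rangle=\delta_{ij}A$.

Put $g(z):=\int_0^1(2\pi t)^{-1}e^{-|z|^{2}/2t}\,dt$, so that
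\begin{equation}\label{eq:g}
0<g(z)\leq C\bigl(1+\log^{+}|z|^{-1}\bigr)e^{-|z|^{2}/2},\qquad|\nabla g(z)|=\frac{e^{-|z|^{2}/2}}{\pi|z|}.
\end{equation}
We describe $m$ near $x$ by the two quantities
\[
U(x,s):=E_x[F_s]=\int g\Bigl(\frac{z-x}{\sqrt s}\Bigr)m(dz),\qquad
Z(x,s):=\frac{E_x[F_s^{2}]^{1/2}}{U(x,s)}.
\]
Both are finite by \eqref{eq:frostman}, \eqref{eq:g} and Kac's moment formula
\begin{equation}\label{eq:kac}
E_x[F_s^{2}]=2\int_0^s\!\!\int\frac{e^{-|z-x|^{2}/2t}}{2\pi t}\,U(z,s-t)\,m(dz)\,dt
\leq2\int g\Bigl(\frac{z-x}{\sqrt s}\Bigr)U(z,s)\,m(dz).
\end{equation}
These formulas also show how $U$ and $Z$ scale. For the measure $c\,m(x+r\,\cdot)$, their values at $(0,s)$ are $c\,U(x,r^{2}s)$ and $Z(x,r^{2}s)$.

\begin{dfn}\label{dfn:matched}
A pair of distinct points $(x,y)$ is \emph{matched} if there is $c\in(0,\infty)$ with the following property. Whenever $0<b<c<b'$, there is a function $\delta(s)$ tending to $0$ as $s\downarrow0$ such that
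\begin{equation}\label{eq:matched}
\bigl(1-\delta(s)Z(x,s)\bigr)U(x,s)\leq U(y,b's),\qquad
\bigl(1-\delta(s)Z(y,bs)\bigr)U(y,bs)\leq U(x,s).
\end{equation}
\end{dfn}

The next theorem reduces rigidity to a property of the measure alone.

\begin{thm}\label{thm:criterion}
Let $m$ be admissible. If some set $G\subset\R^{2}$ of full Lebesgue measure contains no matched pair, then the $m$-Brownian motion is rigid.
\end{thm}

For the proof we may take $G$ to be Borel. Fix a co-adapted coupling $(X,Y)$, with clocks $A^X,A^Y$.

\begin{lem}\label{lem:orth}
Almost surely, $\one_{\{X_t\neq Y_t\}}\,d\langle X^i,Y^j\rangle_t=0$ for all $i,j\in\{1,2\}$.
\end{lem}

\begin{proof}
Put $V_t:=\int_0^t\one_{\{X_s\neq Y_s\}}|d\langle X^i,Y^j\rangle_s|$, and suppose that $\PP(V_\infty>0)>0$. Let $H$ be the set of $(t,\omega)$ such that $X_t$ and $Y_t$ are distinct points of $G$ and
\begin{equation}\label{eq:ratio}
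c_t:=\lim_{\varepsilon\downarrow0}\frac{A^Y_{t+\varepsilon}-A^Y_t}{A^X_{t+\varepsilon}-A^X_t}\quad\text{exists in }(0,\infty).
\end{equation}
This set is jointly measurable.

We claim that $dV$ is a.s.\ carried by $H$. Let $\Sigma:=A^X+A^Y$ and $\alpha:=dA^X/d\Sigma$. The Kunita--Watanabe inequality gives $dV\leq\sqrt{\alpha(1-\alpha)}\,d\Sigma$, so $0<\alpha<1$ holds $dV$-a.e. Lebesgue's differentiation theorem, applied in the time parameter $\Sigma$, now gives \eqref{eq:ratio} $dV$-a.e. Moreover $\int\one_{G^c}(X_t)\,dA^X_t$ is the time that a planar Brownian motion spends in $G^c$, so it vanishes, and likewise for $Y$. As $dV\ll dA^X$ and $dV\ll dA^Y$, the claim follows.

Consider the stopping times $\tau_v:=\inf\{t\mid V_t>v\}$. By a change of variables and Fubini's theorem, for Lebesgue-a.e.\ $v>0$ we have $(\tau_v,\omega)\in H$ a.s.\ on $\{\tau_v<\infty\}$. Fix such a $v$ with $\PP(\tau_v<\infty)>0$, write $\tau:=\tau_v$, and condition on $\{\tau<\infty\}$.

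The filtration is right-continuous, so $c_\tau$ is $\sF_\tau$-measurable. Take a regular conditional law of $(X_{\tau+\cdot},Y_{\tau+\cdot})$ and their clocks given $(X_\tau,Y_\tau,c_\tau)$. By the strong Markov property, its two marginals are the laws of the $m$-Brownian motion with its clock, started at $X_\tau$ and at $Y_\tau$. Choosing a typical value of the conditioning, we obtain distinct $x,y\in G$, a number $c\in(0,\infty)$, and $m$-Brownian motions from $x$ and $y$ on one probability space whose clocks $A,A'$ satisfy $A'_t/A_t\to c$ a.s.\ as $t\downarrow0$.

Let $F,F'$ be the inverses of $A,A'$, and let $0<b<c<b'$. Evaluating at $t=F_s$ gives $bs<A'_{F_s}<b's$ for all small $s$. Hence the probability of
\[
\Omega_s:=\{F'_{bs}\leq F_s\leq F'_{b's}\}
\]
tends to $1$. With $\delta(s):=\PP(\Omega_s^c)^{1/2}$, the Cauchy--Schwarz inequality yields
\[
\EE[F_s]\leq\EE[F'_{b's}]+\delta(s)\EE[F_s^{2}]^{1/2},\qquad
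\EE[F'_{bs}]\leq\EE[F_s]+\delta(s)\EE[(F'_{bs})^{2}]^{1/2}.
\]
This is \eqref{eq:matched}, contrary to the assumption on $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $q\geq0$ be rational. On $\{X_q\neq Y_q\}$, let $\zeta$ be the first meeting time after $q$. By Lemma \ref{lem:orth}, between $q$ and $\zeta$ the two coordinates of $X-Y$ are orthogonal and have equal brackets. So on this interval $X-Y$ is a time change of a planar Brownian motion started away from $0$. Such a process does not reach $0$, and therefore $\zeta=\infty$ a.s. On $\{T<\infty\}$ there are rationals $q\downarrow T$ with $X_q\neq Y_q$. Hence $X_t\neq Y_t$ for all $t>T$.

By Lemma \ref{lem:orth} again, on $\{T<\infty\}$ the four coordinates of $(X_{T+\cdot}-X_T,\,Y_{T+\cdot}-Y_T)$ are pairwise orthogonal continuous local martingales with unbounded brackets. Apply Knight's theorem under $\PP(\cdot\mid E)$ for each $E\in\sF_T$ of positive probability contained in $\{T<\infty\}$. It shows that their Dambis--Dubins--Schwarz Brownian motions form a four-dimensional Brownian motion independent of $\sF_T$. By the definition of the $m$-Brownian motion, $X_{T+\cdot}$ is a function of $X_T$ and the first two of these, and $Y_{T+\cdot}$ is a function of $Y_T$ and the last two. This proves the conditional independence.
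\end{proof}

We record two consequences. Let $P_t(x,\cdot)$ be the transition function. The hypotheses in (2) below hold for $\mathsf K_t=\mathsf K_{0,t}$ whenever $(\mathsf K_{s,t})$ is a measurable stochastic flow of kernels or of maps, in the sense of \cite{LR}, with this one-point motion.

\begin{cor}\label{cor:flow}
Suppose that the $m$-Brownian motion is rigid.
\begin{enumerate}
\item If $(X,Y)$ is a co-adapted coupling in the augmented natural filtration of $X$, then $Y=X$.
\item Let $\mathsf K_t$, $t\geq0$, be jointly measurable random Markov kernels such that $\EE[\mathsf K_t]=P_t$ and $(\EE[\mathsf K_t\otimes\mathsf K_t])_{t\geq0}$ is a semigroup. Then for each $t$, a.s., $\mathsf K_t(x,\cdot)=P_t(x,\cdot)$ for $m$-a.e.\ $x$. In particular, for $t>0$ the kernel $\mathsf K_t$ is not induced by a random map.
\end{enumerate}
\end{cor}

\begin{proof}
(1) On $\{T<\infty\}$, the path $Y_{T+\cdot}$ is determined by $\sF_T$ and $X_{T+\cdot}$, and is conditionally independent of the latter. It is thus $\sF_T$-measurable. Its conditional law $P_{Y_T}$ is not a point mass, so $T=\infty$ a.s.

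(2) The Markov process with semigroup $\EE[\mathsf K_t\otimes\mathsf K_t]$ has a continuous version, since each coordinate does, and this version is a co-adapted coupling. Hence $\mathsf K_tf(x)$ and $\mathsf K_tf(y)$ are uncorrelated for $x\neq y$ and $f\in C_{\mathrm c}(\R^{2})$. Since $m$ has no atoms, $\int f'\,\mathsf K_tf\,dm$ has variance zero for every $f'\in C_{\mathrm c}(\R^{2})$. Now let $f$ and $f'$ range over a countable determining family.
\end{proof}

\section{Rigidity of Liouville Brownian motion}\label{sec:LBM}

Fix $\gamma\in(0,2)$. Let $h$ be the whole-plane Gaussian free field with circle averages $h_\varepsilon(z)$, normalized by $h_1(0)=0$, and let
\[
m=\lim_{\varepsilon\downarrow0}\varepsilon^{\gamma^{2}/2}e^{\gamma h_\varepsilon(z)}\,dz
\]
be the Liouville measure \cite{DS}. In this section $\PP$ refers to the field. Adding a continuous function $f$ to $h$ multiplies $m$ by $e^{\gamma f}$. Up to a constant factor, $m(x+r\,\cdot)$ is the Liouville measure of $h(x+r\,\cdot)$, a field which has the law of $h$ modulo constants. The first two lemmas collect standard facts.

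\begin{lem}\label{lem:LQG}
There are deterministic $a>0$ and $\theta\in(0,1]$ such that a.s., for some random $C$,
\begin{equation}\label{eq:LQGballs}
C^{-1}(1+|x|)^{-a}r^{a}\leq m(B(x,r))\leq C(1+|x|)^{a}r^{\theta},\qquad x\in\R^{2},\ r\in(0,1].
\end{equation}
Moreover, $m$ is a.s.\ admissible.
\end{lem}

\begin{proof}
For dyadic squares $Q\subset[0,\frac12]^{2}$ of side $\ell$ and for $q\in(-\infty,4/\gamma^{2})$ we have $\EE[m(Q)^q]\leq C_q\ell^{\zeta(q)}$, where $\zeta(q)=(2+\gamma^{2}/2)q-\gamma^{2}q^{2}/2$; see \cite[Section 2]{RV}. Use this with $q=-1$ and with some $q>1$ for which $\zeta(q)>2$, and sum over $Q$. For small $\theta$ and large $a$ we find that $\sup_Q\ell^{-\theta}m(Q)$ and $\sup_Q\ell^{a}/m(Q)$ are integrable. For $z\in(\frac12\Z)^{2}$, the measure $e^{-\gamma h_1(z)}m(z+\cdot)$ has the law of $m$, and $h_1(z)$ is a centered Gaussian variable of variance $O(\log(2+|z|))$. The Borel--Cantelli lemma gives \eqref{eq:LQGballs} after increasing $a$.

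For the massive free field, strict increase of $F$ from every starting point is proved in \cite{GRV}; see also \cite[Section 2]{AK}. The whole-plane field can be realized as a massive field plus a continuous function, and multiplying $m$ by a positive continuous function preserves this property.
\end{proof}

\emph{Liouville Brownian motion} is the $m$-Brownian motion for this measure.

\begin{lem}\label{lem:ergodic}
Let $\Lambda>1$, and let $\mathcal A$ be a Borel set of Radon measures that is invariant under multiplication by positive constants. Then a.s., for Lebesgue-a.e.\ $x$, the set of integers $k\geq1$ with $m(x+\Lambda^{-k}\,\cdot)\in\mathcal A$ has asymptotic density $\PP(m\in\mathcal A)$.
\end{lem}

\begin{proof}
Dilation about a fixed $x$ preserves the law of $h$ modulo constants. For test functions $f,f'$ of integral zero, the covariance of $(h,f)$ and $(h(x+r\,\cdot),f')$ tends to $0$ as $r\downarrow0$. This Gaussian system is therefore mixing. Apply Birkhoff's theorem and then Fubini's theorem.
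\end{proof}

We next choose scales at which $U(x,\cdot)$ responds mainly to a single Gaussian coordinate of the field. For a function $\psi\geq0$ write
\[
I_\psi(x,r):=\int\psi\Bigl(\frac{z-x}{r}\Bigr)m(dz),\qquad\text{so that}\quad I_g(x,r)=U(x,r^{2}).
\]
Fix a non-zero smooth $\varphi\colon\R^{2}\to[0,1]$ supported in $\{1\leq|z|\leq2\}$. For $\Lambda\geq16$ let $\chi=\chi_\Lambda\colon\R^{2}\to[0,1]$ be smooth, equal to $1$ on $\{|z|\leq2/\Lambda\}\cup\{|z|\geq\Lambda\}$ and to $0$ on $\{4/\Lambda\leq|z|\leq\Lambda/2\}$. Put $r_k:=\Lambda^{-k}$.

\begin{dfn}
Let $\alpha>0$ and $\lambda\in\{1,2\}$. The index $k$ is \emph{$\lambda$-good at $x$} if
\begin{equation}\label{eq:good}
I_{g\varphi}(x,r_k)\geq\lambda\alpha\,I_g(x,r_k)\qquad\text{and}\qquad
I_{g\chi}(x,r_k)\leq\frac{\alpha}{2\lambda e^{4}}\,I_g(x,r_k).
\end{equation}
\end{dfn}

Consider \eqref{eq:good} with $x=0$, $k=0$ and $\lambda=2$. We first fix $\alpha$ so small that the first inequality has probability at least $0.95$. By dominated convergence, $I_{g\chi_\Lambda}(0,1)\to0$ a.s.\ as $\Lambda\to\infty$. We then fix $\Lambda$ so large that the second inequality has probability at least $0.95$. Finally, we fix an integer $N>6a/\theta$.

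Given $x,y\in\R^{2}$, $b>0$, $n\geq1$, $J\subset\{n+1,\dots,2n\}$ and $\varepsilon\in(0,\frac12]$, put
\[
V_k(x,y):=\int_{\R^{2}\setminus B(x,2r_n)}g\Bigl(\frac{z-y}{\sqrt b\,r_k}\Bigr)m(dz).
\]
Let $\Omega(x,y,b,n,J)$ be the event that every $k\in J$ is $1$-good at $x$ and satisfies
\begin{equation}\label{eq:close}
\bigl|\log U(x,r_k^{2})-\log V_k(x,y)\bigr|\leq\varepsilon .
\end{equation}
The following small-ball estimate is the central step.

\begin{prop}\label{prop:smallball}
There is $C_0$, depending only on $\gamma$, $\varphi$ and $\alpha$, such that
\[
\PP\bigl(\Omega(x,y,b,n,J)\bigr)\leq(C_0\varepsilon)^{\#J}.
\]
\end{prop}

\begin{proof}
The event is unchanged when $m$ is multiplied by a constant, so we regard $h$ modulo constants. The functions $\varphi_k:=\varphi((\cdot-x)/r_k)$ have disjoint supports and equal Dirichlet norms. Hence
\[
h=h^{0}+\sum_{k\in J}\xi_k\varphi_k,
\]
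where the $\xi_k$ are independent centered Gaussian variables, with a common variance depending only on $\varphi$, and are independent of $h^{0}$. Condition on $h^{0}$. Then $m=\exp(\gamma\sum_k\xi_k\varphi_k)\,m^{0}$ for a fixed measure $m^{0}$, and $V_k(x,y)$ does not depend on $\xi$. Let $\Xi\subset\R^{J}$ be the set of $\xi$ for which the event occurs.

Suppose that $\xi,\xi'\in\Xi$ and that $\Delta:=\max_j|\xi'_j-\xi_j|\leq1$, with the maximum attained at $k$. Let $U$ and $U'$ be the values of $U(x,r_k^{2})$ at $\xi$ and $\xi'$, and let $m$ and $I_\psi$ refer to $\xi$. Then
\[
U'-U=\sum_{j\in J}\int\bigl(e^{\gamma(\xi_j'-\xi_j)\varphi_j(z)}-1\bigr)\,g\Bigl(\frac{z-x}{r_k}\Bigr)m(dz).
\]
The integrand for $j=k$ has constant sign. For $j\neq k$, the support of $\varphi_j$ lies where $\chi((\cdot-x)/r_k)=1$. Since $e^{-2}|t|\leq|e^{t}-1|\leq e^{2}|t|$ for $|t|\leq2$, and $k$ is $1$-good, we obtain
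\[
|U'-U|\geq\gamma\Delta\bigl(e^{-2}I_{g\varphi}(x,r_k)-e^{2}I_{g\chi}(x,r_k)\bigr)\geq\tfrac12\gamma\alpha e^{-2}\Delta\,U .
\]
On the other hand, \eqref{eq:close} gives $|U'-U|\leq(e^{2\varepsilon}-1)U\leq4\varepsilon U$. Thus $\Delta\leq C_1\varepsilon$ with $C_1:=8e^{2}/(\gamma\alpha)$.

It follows that $\Xi$ meets each unit lattice cube of $\R^{J}$ in a set of Lebesgue measure at most $(C_1\varepsilon)^{\#J}$. Let $f$ be the density of $\xi_k$ and $C_2:=\sum_{j\in\Z}\max_{[j,j+1]}f$. Summing over the cubes bounds the conditional probability by $(C_1C_2\varepsilon)^{\#J}$.
\end{proof}

To pass from arbitrary points to a lattice we use a crude continuity estimate.

\begin{lem}\label{lem:net}
Almost surely, for every $R\geq1$ there is $C$ such that
\[
|I_\psi(x,r)-I_\psi(x',r)|\leq C|x-x'|^{\theta/3}r^{-a}\,I_g(x,r)
\]
for all $\psi\in\{g,g\varphi,g\chi\}$, $r\in(0,1]$ and $x,x'\in B(0,R)$ with $|x-x'|\leq\frac14$.
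\end{lem}

\begin{proof}
Put $\rho:=|x-x'|$. By \eqref{eq:g} and \eqref{eq:LQGballs}, the ball $B(x,\sqrt\rho)$ contributes at most $C\rho^{\theta/2}\log(1/\rho)$ to each integral. Outside this ball, the bound $|\nabla\psi(z)|\leq C|z|^{-1}e^{-|z|^{2}/2}$ shows that the integrands differ by at most $C\sqrt\rho\,e^{-|z-x|^{2}/8}$. So the integrals differ by at most $C\rho^{\theta/3}$. Finally, $I_g(x,r)\geq C^{-1}r^{a}$ by \eqref{eq:LQGballs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LBM}]
Fix $\varepsilon\in(0,\frac12]$ with $2\Lambda^{4N}(C_0\varepsilon)^{1/2}<1$. Let $R\geq1$ be an integer and $b>0$ a rational number. There are $O(\Lambda^{4Nn})$ pairs of points of $\Gamma_n:=\Lambda^{-Nn}\Z^{2}\cap B(0,R)$, and $2^{n}$ subsets $J$ of $\{n+1,\dots,2n\}$. By Proposition \ref{prop:smallball} and the Borel--Cantelli lemma, a.s.\ the following holds for all such $R$ and $b$:
\begin{equation}\label{eq:BC}
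\text{for all large $n$, no $\Omega(x',y',b,n,J)$ with $x',y'\in\Gamma_n$ and $\#J\geq n/2$ occurs.}
\end{equation}

Choose $z_0<\infty$ and $\kappa>1$ so that each of the events $\{Z(0,1)\leq z_0\}$ and $\{U(0,\kappa)\leq e^{\varepsilon/4}U(0,1)\}$ has probability at least $0.95$. By Lemma \ref{lem:ergodic} and scaling, a.s.\ there is a set $G$ of full Lebesgue measure such that, for every $x\in G$ and every rational $b>0$:
\begin{enumerate}[label=(\alph*)]
\item the $k$ that are $2$-good at $x$ and satisfy $Z(x,r_k^{2})\leq z_0$ have density at least $0.85$;
\item the $k$ with $Z(x,br_k^{2})\leq z_0$ and $U(x,\kappa br_k^{2})\leq e^{\varepsilon/4}U(x,br_k^{2})$ have density at least $0.9$.
\end{enumerate}
Fix a field for which all these statements and those of Lemmas \ref{lem:LQG} and \ref{lem:net} hold. By Theorem \ref{thm:criterion}, it suffices to show that $G$ contains no matched pair.

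Suppose that $x,y\in G$ are matched with constant $c$. Choose a rational $b$ with $b<c<\kappa b$ and an integer $R>|x|+|y|+1$. Let $J_n$ be the set of $k\in\{n+1,\dots,2n\}$ that satisfy the conditions in (a) at $x$ and those in (b) at $y$. For large $n$ we have $\#J_n\geq n/2$, and \eqref{eq:matched} with $b'=\kappa b$ gives
\begin{equation}\label{eq:half}
\bigl|\log U(x,r_k^{2})-\log U(y,br_k^{2})\bigr|\leq\varepsilon/2,\qquad k\in J_n.
\end{equation}

Let $x',y'$ be points of $\Gamma_n$ nearest to $x,y$. By Lemma \ref{lem:net}, replacing $x$ by $x'$ changes each integral in \eqref{eq:good} by $O(\Lambda^{(2a-N\theta/3)n})I_g(x,r_k)=o(1)I_g(x,r_k)$, uniformly in $k\in J_n$. In the same way $U(y',br_k^{2})/U(y,br_k^{2})\to1$ uniformly. Since $x\neq y$, \eqref{eq:g} shows that $B(x',2r_n)$ contributes at most $C\exp(-C^{-1}r_k^{-2})$ to $U(y',br_k^{2})$, whereas $U(y',br_k^{2})\geq C^{-1}r_k^{a}$. Hence also $V_k(x',y')/U(y',br_k^{2})\to1$ uniformly.

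So for all large $n$, every $k\in J_n$ is $1$-good at $x'$ and, by \eqref{eq:half}, satisfies \eqref{eq:close} at $(x',y')$. That is, $\Omega(x',y',b,n,J_n)$ occurs, contradicting \eqref{eq:BC}.
\end{proof}

\section{Rigid diffusions with a prescribed scale function}\label{sec:examples}

In this section we prove Theorem \ref{thm:threshold}-(1), with $\eta$ and $\Psi$ as in that statement. We build a metric and a measure from weights on nested squares. This is a familiar way to obtain sub-Gaussian estimates by a change of metric and measure \cite{KM23}; other spaces with prescribed scale functions are constructed in \cite{Kaj,Mur}. The additional feature here is that the weights record the position of a point in the profile of the measure around it.

Since $\eta$ is doubling, we can fix $\beta>2$ such that
\begin{equation}\label{eq:beta}
\eta(r)\leq v^{2-\beta}\eta(vr),\qquad r\in(0,1],\ v\in(0,\tfrac12].
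\end{equation}
Fix an integer $L\geq5$ with $(L-2)^{2}2^{-\beta}>1$. For $n\geq0$, let $\mathcal Q_n$ be the set of closed squares of the grid $L^{-n}\Z^{2}$; we say that they have level $n$. Each square has $L^{2}$ children, of which the $4L-4$ \emph{boundary} children meet its boundary.

We use three \emph{patterns} $\sigma\in\{0,1,2\}$. Each gives child $i$ a length factor $v_i^\sigma\in[L^{-1},\frac12]$ and a mass factor $p_i^\sigma$, with $\sum_ip_i^\sigma=1$. In all three, $v_i^\sigma=L^{-1}$ for the boundary children.
\begin{itemize}
\item In pattern $0$, $v_i^{0}=L^{-1}$ and $p_i^{0}=L^{-2}$ for all $i$.
\item In pattern $1$, $p_i^{1}=(v_i^{1})^{\beta}$ and all interior children have the same length factor. It lies in $(L^{-1},\frac12)$ by the choice of $L$.
\item In pattern $2$, $p_i^{2}=(v_i^{2})^{\beta}$. It is obtained from pattern $1$ by moving a little mass from one interior child to another.
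\end{itemize}
Put $u_\sigma:=L^{-2}\sum_i\log(Lv_i^\sigma)$. Strict concavity of the logarithm gives $u_2<u_1$.

Let $T_1:=0$ and $T_j:=j!$ for $j\geq2$. Choose a sequence of squares $(D_j)_{j\geq1}$ in which every square of every level occurs infinitely often, and such that $D_j$ has level at most $T_j$.

\begin{dfn}
Set $w(Q)=M(Q)=1$ and $N(Q)=0$ for $Q\in\mathcal Q_0$. Given these three numbers for a square $Q$, select its pattern $\sigma$ as follows. If $M(Q)\leq\Psi(w(Q))$, then $\sigma:=0$. Otherwise let $j$ satisfy $T_j\leq N(Q)<T_{j+1}$, and put $\sigma:=1$ if $Q\subset D_j$ and $\sigma:=2$ if not. For the children $Q^i$ of $Q$ set
\[
w(Q^i):=v_i^\sigma w(Q),\qquad M(Q^i):=p_i^\sigma M(Q),\qquad N(Q^i):=N(Q)+\one_{\{\sigma\neq0\}}.
\]
\end{dfn}

The children along one side of a square receive at most the fraction $1/L$ of its mass. Hence there is a Radon measure $m$ on $\R^{2}$, giving no mass to grid lines, with $m(Q)=M(Q)$ for all $Q$.

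\begin{lem}\label{lem:weights}
Let $Q,Q'\in\mathcal Q_n$.
\begin{enumerate}
\item $M(Q)=w(Q)^{\beta}L^{(\beta-2)(n-N(Q))}$.
\item $L^{2-\beta}\leq M(Q)/\Psi(w(Q))\leq L^{\beta-2}$.
\item If $Q\cap Q'\neq\emptyset$, then $w(Q)\leq Lw(Q')$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows by induction on $n$. The ratio in (2) starts at $1$. By \eqref{eq:beta}, it is multiplied by a factor in $[1,L^{\beta-2}]$ when it is at most $1$, and by a factor in $[L^{2-\beta},1]$ when it exceeds $1$. This proves (2).

For (3), consider the first level at which the ancestors of $Q$ and $Q'$ differ. There the ratio of their weights is at most $L$. From that level on, a common point of $Q$ and $Q'$ lies on the boundary of each ancestor. So all later steps go to boundary children and have length factor $L^{-1}$.
\end{proof}

The functions $\rho_n(z):=\min\{L^{n}w(Q)\mid z\in Q\in\mathcal Q_n\}$ are non-decreasing in $n$. Let $\rho\geq1$ be their limit, and define
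\[
d(x,y):=\inf_{\mathsf c}\int_{\mathsf c}\rho\,ds,
\]
where $\mathsf c$ ranges over rectifiable curves from $x$ to $y$. For each $x$ choose nested squares $Q_n(x)\in\mathcal Q_n$ containing it. Put $w_n(x):=w(Q_n(x))$ for $n\geq0$ and $w_n(x):=L^{-n}$ for $n<0$. Then
\begin{equation}\label{eq:wratio}
L^{-1}\leq w_{n+1}(x)/w_n(x)\leq\tfrac12,\qquad n\in\Z.
\end{equation}

\begin{lem}\label{lem:balls}
The function $d$ is a complete geodesic metric inducing the Euclidean topology. Uniformly in $x\in\R^{2}$ and $n\in\Z$,
\begin{equation}\label{eq:balls}
B_d(x,C^{-1}w_n(x))\subset B(x,L^{-n})\subset B_d(x,Cw_n(x)),\qquad m(B(x,L^{-n}))\asymp\Psi(w_n(x)).
\end{equation}
\end{lem}

\begin{proof}
For $Q\in\mathcal Q_n$ we have $\rho\leq L^{n}w(Q)$ on $\partial Q$, because boundary children have length factor $L^{-1}$. Moving along the sides of the children, we can therefore join a corner of $Q$ to a corner of any child at cost at most $2Lw(Q)$. Iterating and summing a geometric series, we join it to any point of $Q$ at cost at most $4Lw(Q)$.

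For $n\geq0$, the ball $B(x,L^{-n})$ contains $Q_{n+1}(x)$ and meets only those squares of level $n$ that intersect $Q_n(x)$. By Lemma \ref{lem:weights}-(3), $\rho\geq L^{n-1}w_n(x)$ on this ball. These facts and Lemma \ref{lem:weights} give \eqref{eq:balls}. For $n<0$ it follows from $|x-y|\leq d(x,y)\leq2|x-y|+C$ and the fact that unit squares have mass $1$.

Thus $d$ is a length metric with the Euclidean topology whose closed balls are compact. Such a metric is complete and geodesic.
\end{proof}

\begin{prop}\label{prop:fHKE}
The measure $m$ is admissible, $U(x,s)\asymp m(B(x,\sqrt s))$, and $Z$ is bounded. The $m$-Brownian motion satisfies $\mathrm{fHKE}(\Psi)$ with respect to $d$.
\end{prop}

\begin{proof}
We have $4\Psi(r/2)\leq\Psi(r)\leq L^{\beta}\Psi(r/L)$. With $\theta:=\log_L4$, it follows from \eqref{eq:wratio} and \eqref{eq:balls} that
\begin{equation}\label{eq:VD}
C^{-1}(R/r)^{\theta}\leq\frac{m(B(x,R))}{m(B(x,r))}\leq C(R/r)^{\beta},\qquad0<r\leq R.
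\end{equation}
This gives \eqref{eq:frostman}. Summing over dyadic annuli and using \eqref{eq:g}, it also gives $U(x,s)\asymp m(B(x,\sqrt s))$. In particular $U(z,s)\leq C(1+|z-x|/\sqrt s)^{\beta}U(x,s)$, so $Z$ is bounded by \eqref{eq:kac}.

By the Cauchy--Schwarz inequality, $\{F_s>0\}$ has probability at least $Z(x,s)^{-2}$ from $x$. Blumenthal's zero-one law now shows that a.s.\ $F_s>0$ for all $s>0$. The Markov property at rational times shows that $F$ is strictly increasing. So $m$ is admissible.

For the heat kernel we use a theorem of Grigor'yan and Telcs \cite[Theorem 5.15 and Section 6]{GT}. On a strongly local regular Dirichlet space with a geodesic metric and relatively compact balls, $\mathrm{fHKE}(\Psi)$ follows from three conditions: volume doubling, the elliptic Harnack inequality, and comparability with $\Psi(r)$ of the mean exit time from $B_d(x,r)$ started at $x$, for all $x$ and $r>0$.

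Given $x$ and $r$, choose $n$ with $w_n(x)\leq r<w_{n-1}(x)$. By \eqref{eq:wratio} and \eqref{eq:balls}, there are constants $n_0$ and $\delta>0$ such that
\[
B_d(x,\delta r)\subset B(x,L^{-n-n_0-1})\subset B(x,L^{-n-n_0})\subset B_d(x,r)\subset B(x,L^{-n+n_0}).
\]
Hence $m(B_d(x,r))\asymp\Psi(r)$, which gives volume doubling. The harmonic functions are the classical ones, so the same inclusions transfer the classical Harnack inequality to $d$-balls. Finally, by \eqref{eq:VD}, the mean exit time from $B(x,R)$ started at $x$ is
\[
\frac1\pi\int_{B(x,R)}\log\frac{R}{|z-x|}\,m(dz)\asymp m(B(x,R)).
\]
The inclusions then give the required estimate for $B_d(x,r)$.
\end{proof}

It remains to recover a typical point from the masses of the balls around it.

\begin{prop}\label{prop:signature}
There is a set $G$ of full Lebesgue measure such that, for all distinct $x,y\in G$, the sequence $\log m(B(x,L^{-n}))-\log m(B(y,L^{-n}))$, $n\geq0$, is unbounded.
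\end{prop}

\begin{proof}
Let $x$ lie on no grid line, and put $N_n(x):=N(Q_n(x))$. Pattern $0$ changes neither $M/w^{2}$ nor $L^{n}w$. By Lemma \ref{lem:weights}-(2), $M(Q_n(x))/w_n(x)^{2}\asymp\eta(w_n(x))\to0$. Therefore $N_n(x)\to\infty$, and for each $k\geq0$ we can define
\[
S_k(x):=\log\bigl(L^{n}w_n(x)\bigr)\qquad\text{for any $n$ with }N_n(x)=k.
\]
The increments of $S_k(x)$ lie in $[0,\log L]$.

If $x$ is uniformly distributed in a unit square, then at each level it falls into a uniformly chosen child, and the pattern is determined beforehand. Given the past, $S_{k+1}-S_k$ thus has mean $u_\sigma$, where $\sigma$ is the pattern used at that step. For $T_j\leq k<T_{j+1}$, the square being subdivided has level at least $k\geq T_j$, which is at least the level of $D_j$. So $\sigma=1$ if $x\in D_j$, and $\sigma=2$ otherwise. Since $T_j/T_{j+1}\to0$, the strong law for martingales with bounded increments gives, for Lebesgue-a.e.\ $x$,
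\begin{equation}\label{eq:LLN}
\frac{S_{T_{j+1}}(x)}{T_{j+1}}-u_2-(u_1-u_2)\one_{D_j}(x)\longrightarrow0\qquad(j\to\infty).
\end{equation}
Let $G$ be the set of points off the grid lines for which \eqref{eq:LLN} holds.

Suppose that the sequence in the statement is bounded for distinct $x,y\in G$. By \eqref{eq:balls} and Lemma \ref{lem:weights}-(2), we have $w_n(x)\asymp w_n(y)$ and $M(Q_n(x))\asymp M(Q_n(y))$. Lemma \ref{lem:weights}-(1) then shows that $N_n(x)-N_n(y)$ is bounded. Since $S_k$ has bounded increments, $S_k(x)-S_k(y)$ is bounded as well. But $x\in D_j$ and $y\notin D_j$ for infinitely many $j$, and $u_1\neq u_2$. This contradicts \eqref{eq:LLN}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}-(1)]
Lemma \ref{lem:balls} and Proposition \ref{prop:fHKE} give a geodesic metric measure Dirichlet space satisfying $\mathrm{fHKE}(\Psi)$. If $(x,y)$ is matched, then \eqref{eq:matched}, Proposition \ref{prop:fHKE} and \eqref{eq:VD} give $m(B(x,r))\asymp m(B(y,r))$ as $r\downarrow0$. So the set $G$ of Proposition \ref{prop:signature} contains no matched pair, and Theorem \ref{thm:criterion} yields rigidity.

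If $m$ had a non-zero absolutely continuous part, then $m(B(x,r))/r^{2}$ would have a finite positive limit on a set of positive Lebesgue measure, and hence at two points of $G$. Proposition \ref{prop:signature} excludes this. Thus $m$ is singular with respect to Lebesgue measure, and $\en u\perp m$ for all $u\in\mathcal F$.
\end{proof}

\end{document}
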